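\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{ithm}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definit}[prop]{Definition}
\newtheorem{ex}[prop]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\oE}{\mathcal O_E}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\Phibar}{\overline\Phi}
\newcommand{\ttt}{\mathrm t}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\MK}{\mathfrak M}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spec}{Spec}

\title[Fuchsian systems and deformation rings]
{Fuchsian systems and potentially crystalline\\ deformation rings in large weight}
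\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rhobar$ be an $N$-generic $n$-dimensional mod $p$ representation of the Galois group of an unramified $p$-adic field. We determine the normalization of its potentially crystalline deformation ring for any tame inertial type of order $e$ and any Hodge--Tate weights in $[0,h]$, provided that $eh\leq p^r$ and $N\geq 1000\,n^3r$. The weights may thus grow exponentially with $p$. The answer is given by varieties over $\Q$ which parametrize Fuchsian differential systems with three singular points. When $\rhobar$ is semisimple of dimension $2$, we deduce the list of the irreducible components and the equations of each of them.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix an odd prime $p$ and let $F$ be the unramified extension of $\Q_p$ of degree $f$, with absolute Galois group $G_F$. Let $E\supset F$ be a large enough finite extension, with ring of integers $\oE$, uniformizer $\varpi$ and residue field $k_E$. Consider a continuous representation $\rhobar:G_F\to\GL_n(k_E)$ with $n\geq2$. Its potentially crystalline lifts with Hodge--Tate weights $\lambda$ and inertial type $\ttt$ are parametrized by Kisin's framed deformation ring $R(\lambda,\ttt,\rhobar)$ \cite{Ki2}. These rings are the local input of modularity lifting theorems and the subject of the Breuil--M\'ezard conjecture \cite{BM}.

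Caruso, David and M\'ezard have raised the problem of computing them, and have studied it for $n=2$, tame types and weights $\{0,1\}$. They noticed that their answers hardly involve $p$, and asked whether this reflects objects defined over a base common to all primes \cite{CDM1,CDM2}. In their setting, Le Hung, M\'ezard and Morra have since computed the rings for $p>16f+7$ \cite{LHMM}. In any dimension, Le, Le Hung, Levin and Morra have built local models for tame types which are generic enough with respect to $\lambda$ \cite{LLHLM}; this forces the gaps between the weights to be less than $p/n$. The resolutions of Bartlett, Le Hung and Levin \cite{BLL} also concern gaps less than $p$.

For weights much larger than $p$, the structure of the rings has mostly been studied for $\GL_2(\Q_p)$. Reductions are known for small slopes \cite{BG,BhG,Ar} and for large slopes \cite{BLZ,BL}; see \cite{Gu} for other unramified fields. Rozensztajn has described the shape of the generic fibre \cite{Ro}. Using the ghost series \cite{LTXZ}, An has counted the components for wild principal series types and reducible generic $\rhobar$ \cite{An}.

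\subsection*{Presentation of the results}

Given $a,a'\in\Q^n$ and a multiset $\mu$ of $n$ nonnegative integers, we let $\FF(a,a',\mu)$ be the variety of differential systems
\begin{equation}\label{eq:system}
z(z+1)\,\frac{dZ}{dz}=(A_0+zA_\infty)\,Z
\end{equation}
such that $A_0$ is lower triangular with diagonal $a$, $A_\infty$ is upper triangular with diagonal $a'$, the residue $A_\infty-A_0$ has eigenvalues $\mu$, and all solutions are finite sums of rational powers of $z$. It is an affine variety over $\Q$ whose definition involves no prime.

We say that $\rhobar$ is $N$-generic when its tame inertia weights, viewed in $\mathbb R/\Z$, are at least $N/p$ apart at each embedding (Definition~\ref{def:generic}).

\begin{ithm}[\emph{cf} Theorems~\ref{thm:points} and~\ref{thm:main}]\label{ithm:main}
Let $\rhobar$ be $N$-generic, let $\ttt$ be a tame type of order $e$, and let $\lambda$ have weights in $[0,h]$ with $h\geq1$. Assume that, for some integer $r\geq1$,
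\begin{equation}\label{eq:hyp}
eh\leq p^r\qquad\text{and}\qquad N\geq 1000\,n^3r.
\end{equation}
Then, up to formal variables, $R(\lambda,\ttt,\rhobar)$ has the same normalization as an explicit finite product $\prod_\alpha S_\alpha$. Each $S_\alpha$ is a completed local ring of an explicit integral model of a product $\prod_{j\in\Z/f\Z}\FF(a_j,a'_j,\lambda_j)$.
\end{ithm}

There is no genericity assumption on $\ttt$, so the theorem includes crystalline deformation rings. The weights need not be regular and $\rhobar$ need not be semisimple. Since $N$ can be as large as about $p/n$, the weights can reach about $p^{\,p/(1000n^4)}$.

In dimension $2$ the system \eqref{eq:system} is hypergeometric, and we obtain the components themselves.

\begin{ithm}[\emph{cf} Corollary~\ref{cor:dim2}]\label{ithm:dim2}
Assume in addition that $n=2$, that $\rhobar$ is semisimple and that $\lambda$ is regular. The irreducible components of $\Spec R(\lambda,\ttt,\rhobar)$ are indexed by the solutions of explicit linear congruences and inequalities. Up to formal variables, the ring of each component is a completed tensor product of at most $f$ rings $\oE[[X,Y]]/(XY-p^k)$, with explicit exponents $k$.
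\end{ithm}

For instance, take $F=\Q_p$, $\rhobar$ absolutely irreducible and crystalline lifts of weights $\{0,h\}$. There is one component for each integer $m\in[0,\frac h{p-1}]$ such that $\omega_2^{h-m(p-1)}$ occurs in $\rhobar$ on inertia. It is smooth if $m=0$, and has equation $XY=p\,m(h+m)$ otherwise.

Apparent singularities already occur in Kisin's connection \cite{Ki1} and in the algebraic monodromy condition of \cite{LLHLM}, of which our varieties are close relatives. The method of \cite{LLHLM} works on Breuil--Kisin modules, and its error terms lose a power of $p$ linear in $h$. We replace the Breuil--Kisin module by its $(r{+}1)$-fold Frobenius descent, and control this descent by the Dwork--Robba theorem \cite{DR}. The loss becomes logarithmic in $h$. Frobenius descent and averaging over roots of unity are borrowed from the theory of $p$-adic differential equations \cite{CD,CM}. The use of the Galois action on periods to get bounds logarithmic in $h$ goes back to Caruso and Liu \cite{CaLi}.

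\subsection*{Some perspectives}

In Theorem~\ref{ithm:main}, the prime $p$ enters only through the choice of the rational numbers $a_j$, $a'_j$ and of the integral model. For generic $\rhobar$, this gives a concrete form to the uniformity hoped for in \cite{CDM2}.

We do not determine how the components meet, nor how many components $S_\alpha$ has when $n>2$. We say nothing about nongeneric $\rhobar$, which are the main concern of \cite{CDM1}. We have not tried to optimize the constant in \eqref{eq:hyp}.

\subsection*{Organization of the paper}

In \S\ref{sec:def} we set up notation and put the $\varphi$-module of $\rhobar$ in normal form. In \S\ref{sec:fuchs} we define the rings $S_\alpha$ and state the precise form of Theorem~\ref{ithm:main}. Theorem~\ref{ithm:dim2} is deduced in \S\ref{sec:dim2}. The proof of the main theorem occupies \S\ref{sec:proof}.

\section{Representations, types and exponents}\label{sec:def}

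This section introduces the objects attached to $\rhobar$ and $\ttt$. We normalize valuations by $\val(p)=1$, and the cyclotomic character has Hodge--Tate weight $1$. The embeddings $F\to E$ are $\iota_j=\iota_0\circ\mathrm{Frob}^{-j}$ for $j\in\Z/f\Z$, where $\iota_0$ is the inclusion. We write $\lambda_j$ for the multiset of weights at $\iota_j$ and $|\lambda_j|$ for their sum.

\subsection{Tame exponents}

For $\theta\in\Z_{(p)}/\Z$, let $\chi_\theta$ be the character through which inertia acts on $(-p)^\theta$. A tame type is a sum $\bigoplus_{\theta\in\Theta(\ttt)}\chi_\theta$ over a multiset $\Theta(\ttt)\subset\frac1e\Z/\Z$ which is stable under multiplication by $p^f$. The semisimplification of $\rhobar$ defines a multiset $\Theta(\rhobar)$ in the same way.

\begin{definit}\label{def:generic}
The representation $\rhobar$ is \emph{$N$-generic} if, for each $j$, the $n$ members of $p^j\Theta(\rhobar)$ are at mutual distance at least $N/p$ in $\mathbb R/\Z$.
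\end{definit}

From now on $\rhobar$ is $N$-generic and \eqref{eq:hyp} holds. We set $C=12n^2r$, so that $N\geq160\,C$. Note also that $p\geq nN$.

Let $I$ be the disjoint union of the sets $I_j=p^j\Theta(\rhobar)$, which we call \emph{blocks}. For $i\in I$, let $x_i\in[0,1)$ be its representative. We order each block by increasing $x_i$. Multiplication by $p$ defines a permutation $\sigma$ of $I$ taking $I_j$ to $I_{j+1}$. Vectors indexed by $I$ are identified with diagonal matrices.

\subsection{Homogeneous matrices}

A \emph{series} is a formal sum $\sum a_\gamma v^\gamma$ whose exponents $\gamma\in\Z_{(p)}$ have bounded denominators. A \emph{matrix} is a block diagonal $I\times I$ matrix of series. We set
$$\partial=v\frac d{dv},\qquad \varphi(X)_{\sigma i,\sigma k}(v)=X_{ik}(v^p).$$
Let $\pr_{\gamma,m}$ be the operator which keeps the monomials whose exponent is congruent to $\gamma$ modulo $p^m\Z_{(p)}$. The operator $\psi=\varphi^{-1}\circ\pr_{0,1}$ satisfies $\psi(X\varphi(X'))=\psi(X)X'$.

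For $s>0$, put $w_s(\sum a_\gamma v^\gamma)=\inf_\gamma(\val a_\gamma+s\gamma)$. For a matrix we take the minimum over the entries, and for an interval $J$ we put $w_J=\inf_{s\in J}w_s$. We say ``at $s$'' or ``on $J$'' for the circle $\val v=s$ or the annulus $\val v\in J$. The function $s\mapsto w_s(X)$ is concave. We have $w_s(\varphi X)=w_{ps}(X)$ and $w_s(\partial X)\geq w_s(X)$.

\begin{definit}
A matrix is \emph{homogeneous} if the exponents of its $(i,k)$ entry lie in $x_i-x_k+\Z$. We then write $X=X^-+X^0+X^+$ according to the sign of the exponents. We call $X$ \emph{positive} if $X=X^+$, \emph{negative} if $X=X^-$, and \emph{nonpositive} if $X^+=0$.
\end{definit}

Homogeneous matrices are stable under products, $\partial$, $\varphi$ and $\psi$. By genericity, $X^0$ is diagonal and a nonzero exponent has absolute value at least $N/p$. Applying $\psi$, we see that
\begin{equation}\label{eq:pdiv}
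\text{a nonzero exponent divisible by $p$ has absolute value at least $N$.}
\end{equation}
For $s\leq s'$, we also get the inequalities
\begin{equation}\label{eq:gap}
w_{s'}(X^+)\geq w_s(X^+)+\tfrac Np(s'-s),\qquad
w_s(X^-)\geq w_{s'}(X^-)+\tfrac Np(s'-s).
\end{equation}
Between $s=\frac14$ and $s'=\frac p4$ the gain is at least $N/5$.

\subsection{The $\varphi$-module of $\rhobar$}

Let $F_\infty$ be generated over $F$ by a compatible system of $p$-power roots of $-p$, and let $G_\infty$ be its absolute Galois group. Fontaine's contravariant functor attaches to $\rhobar_{|G_\infty}$ an \'etale $\varphi$-module $\bigoplus_j\overline M_j$. Here $\overline M_j$ is a $k_E((v))$-vector space and $\varphi$ maps $\overline M_j$ to $\overline M_{j+1}$. For a family $\varepsilon=(\varepsilon_i)_{i\in I}$, viewed as a row, we put $\varphi(\varepsilon)_{\sigma i}=\varphi(\varepsilon_i)$.

\begin{lem}\label{lem:normal}
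There are bases $(v^{x_i}\bar\varepsilon_i)_{i\in I_j}$ of the $\overline M_j$ such that $\varphi(\bar\varepsilon)=\bar\varepsilon\,\Phibar$, where $\Phibar$ has the following properties. It is homogeneous, nonpositive and triangular for some order on $I$. The matrix $\bar c=\Phibar{}^0$ is invertible and is the diagonal of $\Phibar$. No exponent of $\Phibar{}^-$ is divisible by $p$.
\end{lem}

\begin{proof}
If $\rhobar$ is semisimple, it is tame and we can take $\Phibar=\bar c$. In general, a Jordan--H\"older filtration gives a block triangular $\Phibar$ with such diagonal blocks. A change of basis $1+X$, with $X$ in one off-diagonal block, adds $X\bar c-\bar c\varphi(X)$ to this block. Apart from that, it only affects blocks further from the diagonal. We can thus remove the positive part, and trade a term of exponent $p\gamma<0$ for a term of exponent $\gamma$. We conclude by induction on the distance to the diagonal.
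\end{proof}

We fix these bases. The next lemma is a form of the cyclotomic-freeness argument of \cite{LLHLM}.

\begin{lem}\label{lem:image}
Let $\Gamma$ be the quotient of $G_F$ cut out by all representations over finite local $\oE$-algebras whose residual semisimplification is $\rhobar^{\rm ss}$. Then $G_\infty\to\Gamma$ is surjective.
\end{lem}

\begin{proof}
Otherwise the field cut out by $\Gamma$ meets $F_\infty$ nontrivially. It then contains $(-p)^{1/p}$ and its conjugates. Hence $\F_p(1)$ is a chief factor of $\Gamma$ inside the kernel of $\rhobar^{\rm ss}$. Such factors occur in the $\F_p[G_F]$-module $\mathrm{ad}\,\rhobar^{\rm ss}$. So $\frac1{p-1}\equiv x_i-x_k\pmod\Z$ for some $i,k$ in one block, which contradicts genericity.
\end{proof}

\section{Fuchsian systems attached to $(\lambda,\ttt,\rhobar)$}\label{sec:fuchs}

We now select the varieties $\FF(a,a',\mu)$ which are relevant to our deformation problem, describe the solutions of the corresponding systems, and state the main results.

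\subsection{Construction of $\FF_\alpha$}

If a solution of \eqref{eq:system} is a finite sum of powers of $z$, its exponents lie in the finite set $[\min a,\max a']\cap\bigcup_i(a_i+\Z)$. Having $n$ independent such solutions is therefore a closed condition. We give $\FF(a,a',\mu)$ its reduced structure.

\begin{definit}
Let $\mathcal A$ be the set of $\alpha\in\Z_{(p)}^I$ such that, for each $j$, the classes modulo $\Z$ of the $x_i-\alpha_i$ ($i\in I_j$) form the multiset $p^j\Theta(\ttt)$. For $\alpha\in\mathcal A$, we define $\alpha'$ by $\alpha'_{\sigma i}=p\alpha_i$ and set
$$\FF_\alpha=\prod_{j\in\Z/f\Z}\FF\big((\alpha_i-x_i)_{i\in I_j},\,(\alpha'_i-x_i)_{i\in I_j},\,\lambda_j\big).$$
\end{definit}

On each factor we use the coordinates $b_{ik}=p\,(A_0)_{ik}$ for $i>k$ and $b_{ik}=(A_\infty)_{ik}$ for $i<k$. With $v=pz$ and $Y=v^xZ$, the $f$ systems become
\begin{equation}\label{eq:fuchs}
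(v+p)\,\partial Y=\big(p\alpha+b(v)+v\alpha'\big)\,Y.
\end{equation}
Here $b(v)$ is the homogeneous matrix with exponents in $(0,1)$ and coefficients $b_{ik}$.

\subsection{Normalized solutions}

A term $v^\gamma$ in position $(i,k)$ is called \emph{$\alpha$-resonant} if $\gamma=\alpha_i-\alpha_k$.

\begin{lem}\label{lem:solutions}
Let $b$ be a point of $\FF_\alpha$.
\begin{enumerate}
\item The system \eqref{eq:fuchs} has unique fundamental solutions $Y_0=Av^\alpha$ and $Y_\infty=A'v^{\alpha'}$, with $A$ and $A'$ homogeneous, such that $A-1$ is positive without $\alpha$-resonant terms and $A'-1$ is negative without $\alpha'$-resonant terms.
\item The coefficients of $A$ and $A'$ lie in $\Q[b]$. Those of $A'$ with exponent greater than $-N$ lie in $\Z_{(p)}[b]$.
\item We have $0\leq\alpha_i\leq\frac h{p-1}$ for all $i$, and the exponents of all solutions lie in $[0,2h]$.
\end{enumerate}
\end{lem}

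\begin{proof}
The equation for $A$ expresses $(\gamma-\alpha_i+\alpha_k)$ times the coefficient of $v^\gamma$ in $A_{ik}$ in terms of coefficients of smaller exponent. At a resonant term there is no obstruction, since the solutions have no logarithms, and we take the coefficient to be $0$. The same holds for $A'$, with the factor $\gamma-\alpha'_i+\alpha'_k$. For $-N<\gamma<0$ this factor is a $p$-adic unit by \eqref{eq:pdiv}. This proves (1) and (2).

All exponents of solutions are at least $\min\alpha$, while those of the $k$-th column of $Y_\infty$ are at most $\alpha'_k$. Hence $\min\alpha\leq p\min\alpha$. By Liouville's formula, $\det Y_0$ vanishes only at $v=0$ and $v=-p$. At $v=-p$ the elementary divisors of $Y_0$ are given by $\lambda$. So $(v+p)^hY_0^{-1}$ and $(v+p)^hY_\infty^{-1}$ are finite sums of powers of $v$ too. Comparing their rows gives $-\max\alpha\leq h-p\max\alpha$. Finally, exponents of solutions are at most $\max\alpha'\leq2h$.
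\end{proof}

In particular, $\FF_\alpha$ is empty for all but finitely many $\alpha\in\mathcal A$.

\subsection{From Fuchsian systems to deformation rings}

Consider the homogeneous matrix $v\,\partial\Phibar\cdot\Phibar{}^{-1}$. If all its exponents lie in $(0,1)$, we write it as $\bar b(v)$. When $\rhobar$ is semisimple, $\bar b=0$.

\begin{definit}
The ring $S_\alpha$ is the completion at $\bar b$ of the quotient of $\oE[b]$ by the ideal of polynomials vanishing on $\FF_\alpha$. It is zero if $\bar b$ is not defined or is not a point of this quotient. We write $\widetilde S_\alpha$ for its normalization.

A \emph{Fuchsian triple} over $\oE$ is a triple $(\alpha,b,c)$ where $\alpha\in\mathcal A$, $b$ is an $\oE$-point of $S_\alpha$, and $c$ is a diagonal matrix over $\oE$ lifting $\bar c$. A diagonal matrix $\tau\equiv1\pmod\varpi$ acts on triples by
$$\tau\cdot(\alpha,b,c)=\big(\alpha,\ \tau b\tau^{-1},\ \tau c\,\varphi(\tau)^{-1}\big).$$
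\end{definit}

\begin{thm}\label{thm:points}
Each Fuchsian triple defines a deformation $\rho(\alpha,b,c)$ of $\rhobar$ to $\oE$ which is potentially crystalline of type $(\lambda,\ttt)$, and all such deformations are obtained in this way. The isomorphisms between two of these deformations correspond bijectively to the matrices $\tau$ taking one triple to the other. The construction commutes with finite extensions of $E$.
\end{thm}

\begin{thm}\label{thm:main}
There is a homomorphism
$$R(\lambda,\ttt,\rhobar)[[T_1,\dots,T_{nf}]]\longrightarrow
\prod_{\alpha\in\mathcal A}\widetilde S_\alpha[[U_1,\dots,U_{nf+n^2}]]$$
which identifies its target with the normalization of its source. If $S_\alpha$ is normal, the map to the factor of index $\alpha$ is surjective.
\end{thm}

Both theorems are proved in \S\ref{sec:proof}. We first draw their consequences in dimension~$2$.

\section{Applications in dimension $2$}\label{sec:dim2}

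In this section $n=2$ and, after a twist, $\lambda_j=\{0,h_j\}$ with $h_j\geq1$. For $\alpha\in\mathcal A$ we put $m_i=\alpha'_i-\alpha_i$.

\subsection{The varieties $\FF_\alpha$}

\begin{definit}
We say that $\alpha$ is \emph{admissible at $j$} if $\sum_{i\in I_j}m_i=h_j$ and there is a permutation $\nu$ of $I_j$ such that:
\begin{enumerate}
\item[(i)] $x_i-\alpha_i\equiv x_{\nu(i)}-\alpha'_{\nu(i)}\pmod\Z$ and $\alpha_i\leq\alpha'_{\nu(i)}$ for $i\in I_j$;
\item[(ii)] if $\ttt$ is scalar, the two intervals $[\alpha_i,\alpha'_{\nu(i)}]$ have disjoint interiors.
\end{enumerate}
We say that $\alpha$ is \emph{admissible} if this holds for all $j$.
\end{definit}

\begin{prop}\label{prop:dim2}
Write $I_j=\{1,2\}$. The $j$-th factor of $\FF_\alpha$ is nonempty if and only if $\alpha$ is admissible at $j$. It is then the hyperbola $b_{12}b_{21}=-p\,m_1m_2$ if $m_1m_2\neq0$, and one of the two coordinate axes otherwise.

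For scalar $\ttt$, admissibility at $j$ means that $m_1+m_2=h_j$ and that $|\alpha_1-\alpha_2|$, $|\alpha'_1-\alpha'_2|$ and $h_j$ satisfy the triangle inequalities.
\end{prop}

\begin{proof}
The condition on the residue reads $m_1+m_2=h_j$ and $b_{12}b_{21}=-p\,m_1m_2$. We assume the first equality.

Suppose that the factor has a point. If $\ttt$ is not scalar, each column of $Y_0$ is proportional to a column of $Y_\infty$, which gives (i). If $\ttt$ is scalar, write $\alpha_-<\alpha_+$ and $\alpha'_-<\alpha'_+$ for the entries of $\alpha$ and $\alpha'$ on $I_j$. There is a solution with lowest exponent $\alpha_+$, one with highest exponent $\alpha'_-$, and one divisible by $(v+p)^{h_j}$. Hence
$$\alpha_+\leq\alpha'_+,\qquad\alpha_-\leq\alpha'_-,\qquad\alpha_-+h_j\leq\alpha'_+.$$
These are the triangle inequalities. The last one is equivalent to $\alpha'_-\leq\alpha_+$, so they imply admissibility with the order-preserving matching.

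Suppose that $m_1m_2=0$. Then $\alpha$ is admissible at $j$ with $\nu=\mathrm{id}$. On each axis the system is triangular and is solved by one integration. For some $d\in\Q$, the two integrands are $z^d(z+1)^{-h_j-1}$ and $z^{-d-1}(z+1)^{h_j-1}$. The first has a rational primitive if $d\in\{0,\dots,h_j-1\}$, and has a nonzero residue at $-1$ otherwise. The second yields a logarithm exactly when $d\in\{0,\dots,h_j-1\}$. So the factor is one of the two axes.

Suppose finally that $m_1m_2\neq0$ and that $\alpha$ is admissible at $j$. The hyperbola is a single orbit under diagonal conjugation, so it suffices to find one point. Let $\Lambda_{ik}$ be the set of elements of $[\alpha_k,\alpha'_{\nu(k)}]$ which are congruent to $x_i-x_k+\alpha_k$ modulo $\Z$. The sets $\Lambda_{i1}$ and $\Lambda_{i2}$ are disjoint. This is clear if $\ttt$ is not scalar. If $\ttt$ is scalar, it follows from (ii), since an equality $\alpha_k=\alpha'_l$ would force $k=l$ and $m_k=0$. For both choices of $\nu$, the two sets have $h_j+1$ elements together.

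Choose a determination of the powers of $v$ at $-p$. By Vandermonde's determinant, some linear combination of these $h_j+1$ monomials vanishes there to order $h_j$, and all its coefficients are nonzero. Write it as $Y_{i1}+Y_{i2}$, with $Y_{ik}$ supported on $\Lambda_{ik}$. Then $v^{-\alpha_1-\alpha_2}\det Y$ is a polynomial of degree exactly $h_j$, divisible by $(v+p)^{h_j}$. So $\partial Y\cdot Y^{-1}$ has a simple pole at $-p$ and no other pole. Its leading terms at $0$ and $\infty$ are $\alpha$ and $\alpha'$. Thus $Y$ solves a system \eqref{eq:fuchs}.
\end{proof}

\subsection{Irreducible components}

\begin{cor}\label{cor:dim2}
Assume that $\rhobar$ is semisimple. The irreducible components of $\Spec R(\lambda,\ttt,\rhobar)$ are in bijection with the admissible $\alpha\in\mathcal A$. Put $\mu_j=\prod_{i\in I_j}m_i$. Up to formal variables, the ring of the component of index $\alpha$ is
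$$\mathop{\widehat\bigotimes}_{j\,:\,\mu_j\neq0}\ \oE[[X_j,Y_j]]/(X_jY_j-p\,\mu_j).$$
\end{cor}

\begin{proof}
We have $\bar b=0$ and $\mu_j\in\Z_{(p)}$. By Proposition~\ref{prop:dim2}, $S_\alpha$ vanishes unless $\alpha$ is admissible, and is then a power series ring over the displayed ring. This ring is local and flat, with reduced special fibre and regular generic fibre. So it is a normal domain, and we apply Theorem~\ref{thm:main}.
\end{proof}

\begin{ex}
Take $f=1$, $\ttt$ trivial and $\rhobar$ absolutely irreducible. Then $\sigma$ swaps the two indices, which we label so that $\alpha_1<\alpha_2$. The $m_i$ are integers, say $p\alpha_2-\alpha_1=h+m$ and $p\alpha_1-\alpha_2=-m$. This gives
$$\alpha_1=\frac{h-m(p-1)}{p^2-1},\qquad\alpha_2-\alpha_1=\frac{h+2m}{p+1}.$$
The triangle inequalities become $0\leq m\leq\frac h{p-1}$, and we recover the statement of the introduction. The value $m=0$ gives the reduction found near $a_p=0$ in \cite{BLZ}. The largest value of $m$ gives the one found for slopes in $(0,1)$ in \cite{BG}.
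\end{ex}

\section{The correspondence between triples and deformations}\label{sec:proof}

We prove Theorems~\ref{thm:points} and~\ref{thm:main} by way of an intermediate object, the \emph{\'etale frame} (\S\ref{ssec:frames}). The main analytic tool is in \S\ref{ssec:DR}. We attach an \'etale frame to a Fuchsian triple in \S\ref{ssec:forward}, and to a deformation in \S\ref{ssec:descent}. We recover the triple from the frame in \S\ref{ssec:backward}, and pass from points to rings in \S\ref{ssec:rings}. Throughout, $J=[\frac14,\frac p4]$.

\subsection{Frames}\label{ssec:frames}

\subsubsection*{Review of Kisin's theory}
A representation of type $\ttt$ is crystalline over $F_e=F((-p)^{1/e})$. We apply \cite{Ki1} over $F_e$, with variable $u=v^{1/e}$. The descent datum to $F$ is a grading by $\frac1e\Z/\Z$, in which $u$ has degree $-\frac1e$ and $\varphi$ multiplies degrees by $p$ (see \cite{CL}). The type is $\ttt$ when the degrees of the filtered $\varphi$-module $D=\bigoplus D_j$ form the multiset $p^j\Theta(\ttt)$ on $D_j$. Bases $d=(d_i)_{i\in I}$ of $D$ are always compatible with blocks and degrees. We write $\varphi(d)=d\,\Phi_D$.

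We use the following facts. All the constructions involved are functorial.

\begin{enumerate}
\item[(K1)] An effective graded filtered $\varphi$-module $D$ defines a vector bundle $\MM=\bigoplus\MM_j$ on the punctured open $v$-disc, with a Frobenius and a meromorphic connection. Over the $u$-disc, $D$ is its space of horizontal sections, compatibly with $\varphi$. These sections generate $\MM$ away from the points $v^{p^i}=-p$ ($i\geq0$). The Frobenius is invertible away from $v=-p$. At $v=-p$ the connection has a simple pole, and the filtration of $D$ is given by the order of vanishing. Any lattice at $v=-p$ which contains the horizontal sections, and on which the pole is simple, comes from a unique filtration \cite[\S1.2]{Ki1}.

\item[(K2)] Suppose that $\MM$ has a basis on some $(0,s]$ in which the matrix of $\varphi$ and its inverse have coefficients in $\oE$. Then $D$ is weakly admissible. The basis spans the \'etale $\varphi$-module of a $G_\infty$-stable lattice in the associated representation \cite[Theorem~1.3.8, Proposition~2.1.5]{Ki1}, \cite[Theorem~6.3.3]{Ke}.

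\item[(K3)] A lift $\rho$ of type $(\lambda,\ttt)$ has a Breuil--Kisin module $\MK$, which is an $\oE[[u]]$-structure on $\MM$ and on the \'etale $\varphi$-module of $\rho$. Let $\Phi_\MK$ be its Frobenius matrix in a graded basis $\mathbf m$. Then $(v+p)^h\Phi_\MK^{-1}$ has entries in $\oE[[u]]$, and the $j$-th block of $\Phi_\MK$ has determinant $(v+p)^{|\lambda_j|}$ up to a unit. There is a basis $d=\mathbf m\,Y_\MK$ of $D$ with $Y_\MK\equiv1\pmod u$.

\item[(K4)] Let $\Omega\in M_n(A_{\inf}\otimes\oE)$ be the period matrix of $\MK$. Then $\Omega Y_\MK$ is the matrix of crystalline periods, on which each element of $G_{F_e}$ acts by left multiplication by an element of $\GL_n(\oE)$ \cite[Proposition~2.1.5]{Ki1}. Moreover $\mathfrak t^h\Omega^{-1}$ has entries in $A_{\inf}\otimes\oE$, where $\mathfrak t\in A_{\inf}$ is nonzero modulo $p$ and $\varphi(\mathfrak t)=(v+p)\mathfrak t$ \cite[Theorem~3.2.2]{Li}.
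\end{enumerate}

\subsubsection*{\'Etale frames}
A \emph{frame} of $D$ on an interval is a family $\varepsilon$ such that $(v^{x_i}\varepsilon_i)_{i\in I_j}$ is a basis of $\MM_j$ there. We denote it by the matrix $Y$ such that $d=\varepsilon Y$. Its connection matrix $B$ and its Frobenius matrix $\Phi$ are homogeneous, and are given by
$$B=\partial Y\cdot Y^{-1},\qquad Y\Phi_D=\Phi\,\varphi(Y).$$
The other frames are the $gY$ with $g$ homogeneous and invertible. The Frobenius matrix of $gY$ is $g\Phi\varphi(g)^{-1}$.

\begin{definit}
An \emph{\'etale frame} is a frame on $(0,\frac p2]$ such that $\Phi$ and $\Phi^{-1}$ are nonpositive with coefficients in $\oE$, $\Phi\equiv\Phibar\pmod\varpi$, and $w_{1/2}(\Phi^{\pm1})\geq-C$.
\end{definit}

By concavity, $w_s(\Phi^{\pm1})\geq-2Cs$ for $s\leq\frac12$.

An \'etale frame defines a deformation of $\rhobar$. Indeed, (K2) gives a representation of $G_F$ and a $G_\infty$-stable lattice whose reduction is identified with $\rhobar_{|G_\infty}$. As $G_\infty$ surjects onto the tame quotient of $G_F$, the residual semisimplification is $\rhobar^{\rm ss}$. By Lemma~\ref{lem:image}, the lattice is $G_F$-stable and its reduction is $\rhobar$.

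\begin{lem}\label{lem:compare}
Let $Y$ and $gY$ be two \'etale frames of $D$.
\begin{enumerate}
\item If $g$ has coefficients in $\oE$, then $g^+=0$ and $w_J(g^-)\geq N/5$.
\item If $w_J(g-1)\geq5C$, then $g-1$ has coefficients in $\varpi\oE$. The two frames then define the same deformation.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi$ and $\Phi'$ be the two Frobenius matrices, so that $g=\Phi'\varphi(g)\Phi^{-1}$.

(1) We have $g^+=(\Phi'\varphi(g^+)\Phi^{-1})^+$. By \eqref{eq:gap}, this gives $w_{1/2}(g^+)\geq w_{1/2}(g^+)+N/5-2C$, so $g^+=0$. Next, $w_{ps}(g)\geq w_s(g)-4Cs$ for $s\leq\frac12$. Since $\liminf_{s\to0}w_s(g)\geq0$, summing gives $w_{p/2}(g)\geq-3C$. By \eqref{eq:gap}, $w_J(g^-)\geq N/4-3C$.

(2) From $\Phi'-\Phi=(g-1)\Phi-\Phi'\varphi(g-1)$ we get $w_{1/4}(\Phi'-\Phi)\geq4C$. This matrix is nonpositive, so the same bound holds at every $s\leq\frac14$. Now
$$g-1=\Phi'\varphi(g-1)\Phi^{-1}+(\Phi'-\Phi)\Phi^{-1}$$
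shows that $w_s(g-1)\geq\min(w_{ps}(g-1),4C)-4Cs$ for $s\leq\frac14$. By iteration, $w_s(g-1)\geq2C$ for all these $s$. We let $s$ tend to $0$.
\end{proof}

\subsection{Extraction of monomials}\label{ssec:DR}

We use the Dwork--Robba theorem in the following form (\cite{DR}, \cite[Chapter~IV, \S3]{DGS}). Let $Y(y)$ be an invertible $n\times n$ matrix of analytic functions on a circle, with Gauss valuation $w$, and put $G_k=y^k\frac{d^kY}{dy^k}Y^{-1}$. Then, for $k\geq1$,
\begin{equation}\label{eq:DR}
w(G_k/k!)\geq\min_{0\leq l<n}w(G_l)-(n-1)\lfloor\log_pk\rfloor.
\end{equation}
The bound does not involve the size of $Y$ or of $Y^{-1}$.

\begin{lem}\label{lem:DR}
Let $Y$ be a matrix which is analytic and invertible at $s$. Assume that $w_s(\partial Y\cdot Y^{-1})\geq-\beta$ with $\beta\geq0$. Then, for any row $z$ of series converging at $s$, any $\gamma$ and any $m\geq1$,
$$w_s\big(\pr_{\gamma,m}(z)\,Y^{-1}\big)\geq w_s(zY^{-1})-n(\beta+m).$$
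\end{lem}

\begin{proof}
We work in one block, with a variable $y=v^{1/e'}$ such that $p\nmid e'$ and all exponents become integers. We have $w_s(G_l)\geq-l\beta$ for all $l$. If $\zeta^{p^m}=1$, then $\val(\zeta-1)\geq p^{-m}$ and
$$Y(\zeta y)Y(y)^{-1}=\sum_{k\geq0}(\zeta-1)^kG_k/k!.$$
Since $p\geq n$, we have $kp^{-m}-(n-1)\lfloor\log_pk\rfloor\geq-(n-1)m$. By \eqref{eq:DR}, the sum has valuation at least $-(n-1)(\beta+m)$. Writing $z=(zY^{-1})Y$, we get
$$w_s\big(z(\zeta y)Y^{-1}\big)\geq w_s(zY^{-1})-(n-1)(\beta+m).$$
We conclude with the formula $\pr_{\gamma,m}(z)=p^{-m}\sum_\zeta\zeta^{-e'\gamma}z(\zeta y)$.
\end{proof}

\subsection{From triples to \'etale frames}\label{ssec:forward}

Let $(\alpha,b,c)$ be a Fuchsian triple, and take $Y_0$, $Y_\infty$, $A$, $A'$ from Lemma~\ref{lem:solutions}. Let $D$ have basis $d$, with $d_i$ of degree $x_i-\alpha_i$. Define its Frobenius by $Y_0\Phi_D=Y_\infty c$. The matrix $\Phi_D$ is constant and multiplies degrees by $p$. By (K1), $D$ has a unique filtration for which $Y_0$ is a frame on $(\frac1p,\infty)$. It has type $(\lambda,\ttt)$, and the Frobenius matrix of $Y_0$ is $A'c\,\varphi(A)^{-1}$.

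\begin{lem}\label{lem:bounds}
We have $w_2(A^{\pm1})\geq-C$ and $w_{1/2}(A'^{\pm1})\geq-C$. The matrices $A'^{\pm1}$ have coefficients in $\oE$, and $A'c\equiv\Phibar\pmod\varpi$.
\end{lem}

\begin{proof}
By \eqref{eq:fuchs}, Lemma~\ref{lem:DR} applies with $\beta=1$ at $s=2$ and at $s=\frac12$. The exponents in the $i$-th row $y_i$ of $Y_0$ lie in $[0,2h]\cap(x_i+\frac1e\Z)$. So they are distinct modulo $p^{r+1}$. As $A-1$ has no resonant term, $\pr_{\alpha_i,r+1}(y_i)$ is the $i$-th row of $v^\alpha$. Its product with $Y_0^{-1}$ is the $i$-th row of $A^{-1}$. Hence $w_2(A^{-1})\geq-n(r+2)$. The $j$-th block of $A$ has determinant $(1+v/p)^{|\lambda_j|}$, so $w_2(A)\geq-n^2(r+2)\geq-C$. The same argument applies to $A'$, whose blocks have determinant $(1+p/v)^{|\lambda_j|}$.

It follows that the coefficients of $A'^{\pm1}$ of exponent at most $-2C-2$ are divisible by $p$. The other ones are integral by Lemma~\ref{lem:solutions}(2). Modulo $\varpi$, both $A'$ and $\Phibar\bar c^{-1}$ solve $v\,\partial X=\bar b(v)X$. So $\Phibar\bar c^{-1}=A'Z$ modulo $\varpi$, where all exponents of $Z$ are divisible by $p$. We apply $\pr_{0,1}$. By Lemma~\ref{lem:normal} and \eqref{eq:pdiv}, we get $1=Z$.
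\end{proof}

\begin{prop}\label{prop:forward}
There is a unique positive homogeneous $X$ with $w_{1/4}(X)\geq N/5$ such that the Frobenius matrix $\Phi$ of $(1+X)Y_0$ is nonpositive. This frame extends to an \'etale frame, and $\Phi\equiv A'c\pmod p$.
\end{prop}

\begin{proof}
We work on $[\frac14,\frac12]$, with valuation $w$. Put $\Phi_0=A'c$ and write $\Phi_0\varphi(A)^{-1}=(1+Z)\Phi_0$. By \eqref{eq:gap} and Lemma~\ref{lem:bounds}, we have $w_{p/4}(A^{\pm1}-1)\geq N/4-1-C$. So $w(Z)\geq N/4-1-3C\geq N/5$. The Frobenius matrix of $(1+X)Y_0$ is $W(X)\Phi_0$, where
$$W(X)=(1+X)(1+Z)\,\Phi_0\,\varphi(1+X)^{-1}\Phi_0^{-1}.$$
It is nonpositive if and only if $W(X)^+=0$. For positive $X$ we have $w(\Phi_0\varphi(X)\Phi_0^{-1})\geq w(X)+N/5-2C$. Therefore $X\mapsto X-W(X)^+$ is a contraction of the ball $w(X)\geq N/5$.

At its fixed point, $W(X)^{\pm1}-1$ is nonpositive of valuation at least $N/5$. So $\Phi=W(X)\Phi_0$ has all the required properties. The frame is defined on $[\frac14,\frac p2]$. The formula $\varepsilon=\varphi(\varepsilon)\Phi^{-1}$ extends it to $(0,\frac p2]$.
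\end{proof}

We define $\rho(\alpha,b,c)$ as the deformation attached to this \'etale frame. By uniqueness, replacing the triple by $\tau\cdot(\alpha,b,c)$ replaces the frame $\varepsilon$ by $\varepsilon\tau^{-1}$. Thus $\tau$ induces an isomorphism of deformations.

\subsection{From deformations to \'etale frames}\label{ssec:descent}

Let $\rho$ be a lift of $\rhobar$ to $\oE$ of type $(\lambda,\ttt)$. We keep the notation of (K3) and (K4).

\begin{lem}\label{lem:kisin}
Let $t\in[p^{-r-2},p^{-r}]$ and assume that $t$ is not a power of $p$. Then $w_t(Y_\MK^{\pm1})\geq-nhp$ and $w_t(\partial Y_\MK\cdot Y_\MK^{-1})\geq-(2r+5)$.
\end{lem}

\begin{proof}
For a matrix $X$, write $X^{(m)}=X\varphi(X)\cdots\varphi^{m-1}(X)$. Then $Y_\MK$ is the limit of $\Phi_\MK^{(m)}(\Phi_D^{(m)})^{-1}$, where $\Phi_D=\Phi_\MK\bmod u$ and $p^h\Phi_D^{-1}$ is integral. The difference between the terms of index $m+1$ and $m$ has valuation at least
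$$p^mt/e-h(m+1)\geq h\,(p^{m-2r-2}-m-1)\geq-hp.$$
So $w_t(Y_\MK)\geq-hp$. The determinants of the blocks have constant term $1$, so $w_t(Y_\MK^{-1})\geq-(n-1)hp$.

Embed $u$ in $A_{\inf}$ as usual, and let $\tilde w$ be the Gauss valuation with $\tilde w(p)=1$ and $\tilde w(v)=t$. It is multiplicative and Galois invariant. We extend it to the completed fraction field, and then to coefficients in $E$ using a $\Z_p$-basis of $\oE$. On functions of $u$ we have $w_t-1\leq\tilde w\leq w_t$. By (K4), $\tilde w(\Omega^{-1})\geq-\frac{ht}{p-1}\geq-1$.

Let $q\in A_{\inf}$ be the Teichm\"uller lift of a compatible system of primitive $p$-power roots of unity. Then $\tilde w(q-1)=\frac{pt}{p-1}\in(t,1)$. In the product
$$\log q=(q-1)\prod_{i\geq0}\frac{q^{p^{i+1}}-1}{p\,(q^{p^i}-1)}$$
each factor is a distinguished element divided by $p$. Hence $\tilde w(\log q)\leq1$.

For each integer $a$, some $g\in G_{F_e}$ takes $u$ to $q^au$. By (K4), the matrix $Y_\MK(q^au)Y_\MK(u)^{-1}$ lies in $g(\Omega)^{-1}\GL_n(\oE)\,\Omega$. Its valuation is therefore at least $-1$. Let $\Sigma_m$ be the $m$-th finite difference at $0$ of this function of $a$. Then $\tilde w(\Sigma_m)\geq-1$. The $m$-th difference multiplies $u^l$ by $(q^l-1)^m$, so we also have $\tilde w(\Sigma_m)\geq mt-nhp-2$, and
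$$e\log q\cdot\partial Y_\MK\cdot Y_\MK^{-1}=\sum_{m\geq1}(-1)^{m-1}\Sigma_m/m.$$
We use the first bound for $m<p^{2r+4}$ and the second one for the other $m$. Since $nhp+2\leq p^{r+2}$, all terms have valuation at least $-(2r+4)$.
\end{proof}

\begin{prop}\label{prop:descent}
The deformation $\rho$ is defined by an \'etale frame $Y$ such that, for a suitable basis of $D$ and all $s\in[2,\frac p2]$, we have $w_s(B)\geq-C$ and $w_s(Y^{\pm1})\geq-hp^2$.
\end{prop}

\begin{proof}
\emph{Step 1: descent.}
Put $\ell=r+1$. Modulo $\varpi$, write $\mathbf m=\bar\varepsilon\,\overline Q$, so that $\overline Q\,\Phi_\MK=\Phibar\,\varphi(\overline Q)$. By Lemma~\ref{lem:normal}, $\psi(\Phibar)$ is an invertible constant diagonal matrix. So $\psi(\overline Q\,\Phi_\MK)$ and $\psi^\ell(\overline Q\,\Phi_\MK^{(\ell)})$ are products of such a matrix with $\overline Q$. In particular, the lowest exponent $\gamma$ of $\overline Q$ satisfies $\gamma\geq\gamma/p$, so $\gamma\geq0$.

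Lift $\overline Q$ to a matrix $Q$ over $\oE$ with the same exponents, and set
$$H=\psi^\ell\big(Q\,\Phi_\MK^{(\ell)}\big),\qquad P=\pr_{0,\ell}(QY_\MK)\,Y_\MK^{-1}.$$
After multiplying $Q$ by a constant diagonal matrix of units, we have $H\equiv\overline Q\pmod\varpi$. The relation $Y_\MK\Phi_D^{(\ell)}=\Phi_\MK^{(\ell)}\varphi^\ell(Y_\MK)$ gives
\begin{equation}\label{eq:HP}
\varphi^\ell(H)=P\,\Phi_\MK^{(\ell)},\qquad\varphi^\ell(HY_\MK)=P\,Y_\MK\Phi_D^{(\ell)}.
\end{equation}
Let $s\in[\frac12,\frac{3p}4]$ with $s\neq1$, and put $t=s/p^\ell$. Lemmas~\ref{lem:DR} and~\ref{lem:kisin} give $w_t(P)\geq-n(3r+6)\geq-9nr$.

\emph{Step 2: $H$ is invertible on $(0,\frac p2]$.}
We denote the $j$-th block by an index $j$. Let $o_j\geq0$ be the lowest exponent of $\det\overline Q_j$. We have $po_j=o_{j+1}+|\lambda_{j+1}|$, so $o_j\leq\frac{nh}{p-1}$. As $s\leq p$, we have $w_t(v^{p^i}+p)=p^it$ for $i<\ell$. Hence $w_t(\det\Phi_{\MK,j+\ell}^{(\ell)})=t(p^\ell o_j-o_{j+\ell})$. Put $\xi=v^{-o_j}\det H_j$. By \eqref{eq:HP},
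$$w_s(\xi)=w_t(\det P_{j+\ell})-t\,o_{j+\ell},\qquad0\leq t\,o_{j+\ell}\leq1.$$
The series $\xi$ has integer exponents, coefficients in $\oE$ and unit constant term. Take $s=\frac{3p}4$. For $m\geq1$, the coefficient of $v^{-m}$ in $\xi$ has valuation at least $\frac{3p}4m-9n^2r-1>\frac p2m$. So $\xi$ is invertible on $(0,\frac p2]$, with $w_s(\xi)=0$. For $s\leq\frac p2$ we deduce $w_t(\det P_{j+\ell})\leq1$, and then $w_t(P^{-1})\geq-9n(n-1)r-1$.

\emph{Step 3: estimates.}
By Step 2, $Y=HY_\MK$ is a frame on $(0,\frac p2]$. It spans the \'etale $\varphi$-module of $\rho$ and lifts $\bar\varepsilon$. So $\Phi^{\pm1}$ has coefficients in $\oE$ and $\Phi\equiv\Phibar$. By \eqref{eq:HP}, after a change of basis of $D$,
\begin{gather*}
\varphi^\ell(Y)=PY_\MK,\qquad\varphi^\ell(\Phi)=P\,\Phi_\MK\,\varphi(P)^{-1},\\
p^\ell\varphi^\ell(B)=\partial P\cdot P^{-1}+P\,(\partial Y_\MK\cdot Y_\MK^{-1})\,P^{-1}.
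\end{gather*}
Since $ht\leq1$, the second formula gives $w_{1/2}(\Phi^{\pm1})\geq-9n^2r-2\geq-C$. For $s\in[2,\frac p2]$, the third one gives $w_s(B)\geq-9n^2r-3r-7\geq-C$, and the first one gives $w_s(Y^{\pm1})\geq-hp^2$.

\emph{Step 4: removal of $\Phi^+$.}
By Step 3, the exponents of $\Phibar{}^{\pm1}$ are at least $-2C$. So $X\mapsto\Phibar\varphi(X)\Phibar{}^{-1}$ raises the lowest exponent of a positive matrix over $k_E$ by at least $N/2-4C$. Besides, $X\mapsto(X\Phibar)^+$ is bijective on positive matrices, with inverse $X\mapsto(X\Phibar{}^{-1})^+$. Hence $X\mapsto(X\Phibar-\Phibar\varphi(X))^+$ is bijective as well.

By $\varpi$-adic approximation, we find $g$ such that $g-1$ is positive with coefficients in $\varpi\oE$ and $g\Phi\varphi(g)^{-1}$ is nonpositive. The inverse of this matrix is nonpositive too, because $\Phibar{}^{-1}$ is. As $w_s(g^{\pm1})\geq0$ for all $s$, the frame $gY$ satisfies the same estimates as $Y$.
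\end{proof}

\subsection{From \'etale frames to triples}\label{ssec:backward}

We first find $\alpha$. We then correct the frame so that it becomes exactly Fuchsian.

\begin{lem}\label{lem:monomial}
Let $Y$ be as in Proposition~\ref{prop:descent}. After a change of basis of $D$, we have $Y=Av^\alpha$ with $\alpha\in\mathcal A$, $A$ homogeneous and $w_{p/4}(A-1)\geq N/5$.
\end{lem}

\begin{proof}
For a row $z$, put $\mathbf w(z)=w_{p/4}(zY^{-1})$. By \eqref{eq:gap}, $w_{p/4}(B-B^0)\geq N/4-1-C$. So the $i$-th row $y$ of $Y$ satisfies
\begin{equation}\label{eq:row}
\mathbf w\big((\partial-B^0_{ii})\,y\big)\geq N/4-1-C.
\end{equation}
Write $y=\sum y_\gamma v^\gamma$ and put $L=hp^2$. If $|\gamma|>L$, the bounds on $Y$ at $2$ and $\frac p2$, and on $Y^{-1}$ at $\frac p4$, give $\mathbf w(y_\gamma v^\gamma)\geq L(\frac p4-4)\geq p$. Thus \eqref{eq:row} remains true when these terms are removed from $y$.

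The remaining exponents lie in $[-L,L]\cap(x_i+\frac1e\Z)$. So they are distinct modulo $p^m$, where $m=r+3$. For each of them, Lemma~\ref{lem:DR} gives
$$\val(\gamma-B^0_{ii})+\mathbf w(y_\gamma v^\gamma)\geq N/4-1-C-n(C+m).$$
At most one of these exponents satisfies $\val(\gamma-B^0_{ii})\geq m$. For all the others, $\mathbf w(y_\gamma v^\gamma)\geq N/4-2nC\geq N/5$. Since $\mathbf w(y)=0$, the exceptional exponent exists. We call it $\alpha_i$.

Let $\kappa$ be the constant matrix whose $i$-th row is $y_{\alpha_i}$. We have shown that $w_{p/4}(v^\alpha\kappa Y^{-1}-1)\geq N/5$, so $\kappa$ is invertible. Its $i$-th row involves only basis vectors of degree $x_i-\alpha_i$. Hence $d\kappa^{-1}$ is a graded basis with these degrees, and $\alpha\in\mathcal A$.
\end{proof}

\begin{prop}\label{prop:newton}
Let $Y=Av^\alpha$ be an \'etale frame, with $A$ homogeneous and $w_{p/4}(A-1)\geq N/5$. Consider pairs $(X,\Delta)$ of homogeneous matrices such that $X$ is analytic on $J$, $X^0=0$, and all terms of $\Delta$ are $\alpha$-resonant. Give such a pair the valuation $\min(w_J(X),w_{p/4}(\Delta))$. There is a unique pair of valuation at least $5C$ such that:
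\begin{enumerate}
\item[(a)] $(1+X)A(1+\Delta)-1$ is positive, without $\alpha$-resonant terms;
\item[(b)] $(1+X)\,\Phi\,\varphi(A)\,\varphi(1+\Delta)$ is nonpositive, without negative $\alpha'$-resonant terms.
\end{enumerate}
Its valuation is at least $N/5-4C$.
\end{prop}

\begin{proof}
Let $\pi_0$ and $\pi_\infty$ be the projections onto the terms forbidden by (a) and by (b). We measure their images by $w_{p/4}$ and $w_{1/4}$ respectively. Applying them to the two matrices of the statement gives a map $\mathcal N(X,\Delta)$, and we seek its zeros. The map $\varphi$ is an isometry from $\alpha$-resonant matrices at $\frac p4$ onto $\alpha'$-resonant matrices at $\frac14$.

Write $\mathrm{res}$ for the $\alpha'$-resonant part. It commutes with multiplication by $\alpha'$-resonant matrices. The $\alpha'$-resonant exponents are divisible by $p$, so \eqref{eq:pdiv} gives $w_{1/4}(\mathrm{res}\,\Phi^-)\geq N/4-C$. It follows that $\mathcal N(0)$ has valuation at least $N/5-C$. The bilinear part of $\mathcal N$ lowers valuations by at most $C$.

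We compare the linear part of $\mathcal N$ with
$$\mathcal L(X,\Delta)=\Big(X^-+\Delta,\ \ \pi_\infty\big(X^+\Phi+\Phi\varphi(\Delta^+)\big)+\Phi^0\varphi(\Delta^-)\Big).$$
The difference consists of terms containing $A-1$, of $\pi_0(X^+)$, of $\pi_\infty(X^-\Phi)$ and of $(\mathrm{res}\,\Phi^-)\,\varphi(\Delta^0+\Delta^-)$. By the above bounds and \eqref{eq:gap}, it raises valuations by at least $N/5-C$.

The equation $\mathcal L(X,\Delta)=(y_0,y_\infty)$ has a unique solution, given successively by
\begin{align*}
\Delta^0+\Delta^+&=y_0^0+y_0^+,\\
X^+&=\big((y_\infty-\Phi\varphi(\Delta^+))^+\,\Phi^{-1}\big)^+,\\
\Phi^0\varphi(\Delta^-)&=y_\infty^--\mathrm{res}\big(X^+\Phi+\Phi\varphi(\Delta^+)\big)^-,\\
X^-&=y_0^--\Delta^-.
\end{align*}
The second line uses that $\Phi^{\pm1}$ is nonpositive. So $\mathcal L^{-1}$ lowers valuations by at most $3C$. Since $N/5\geq32C$, the map $\mathrm{id}-\mathcal L^{-1}\mathcal N$ is a contraction of the ball of valuation at least $5C$. It takes $0$ to a point of valuation at least $N/5-4C$.
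\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
\emph{Every deformation is obtained.}
Given $\rho$, take $Y=Av^\alpha$ from Lemma~\ref{lem:monomial} and $(X,\Delta)$ from Proposition~\ref{prop:newton}. The matrix $v^{-\alpha}(1+\Delta)v^\alpha$ is constant and preserves degrees. We use it to change the basis of $D$, and let $Y_1$ be the frame $(1+X)Y$ on $J$ written in the new basis. By (a) and (b),
$$Y_1=A_1v^\alpha\ \text{ at }\tfrac p4,\qquad Y_1\Phi_D=A_1'\,c\,v^{\alpha'}\ \text{ at }\tfrac14.$$
Here $c$ is constant diagonal, and $A_1$, $A_1'$ are normalized as in Lemma~\ref{lem:solutions}. We have $w_{p/4}(A_1-1)>0$ and $w_{1/4}(\Phi^{-1}A_1'c-1)>0$. So $A_1^{-1}-1$ is positive, and $(A_1'c)^{\pm1}$ is nonpositive, integral and congruent to $\Phibar{}^{\pm1}$. In particular $c$ lifts $\bar c$.

Let $B_1$ be the connection matrix of $Y_1$. By (K1), $(v+p)B_1$ is analytic on $J$, so it has a single expansion there. Read at $\frac p4$, this expansion is $p\alpha$ plus terms of positive exponent. Read at $\frac14$, it is $v\alpha'$ plus terms of exponent less than $1$, and it is integral and congruent to $v\,\partial\Phibar\cdot\Phibar{}^{-1}$. Thus $Y_1$ solves a system \eqref{eq:fuchs}, the point $\bar b$ is defined, and $b$ lifts it.

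In the same way, the exponents of $Y_1$ are bounded below and above. By (K1) the residue at $-p$ has eigenvalues $\lambda$. So $(\alpha,b,c)$ is a Fuchsian triple, with filtered $\varphi$-module $D$ and with $Y_0=Y_1$. Its \'etale frame is $gY$ with $w_J(g-1)\geq N/5-4C$. By Lemma~\ref{lem:compare}(2), $\rho=\rho(\alpha,b,c)$.

\emph{Isomorphisms.}
Consider an isomorphism $\rho(\alpha,b,c)\simeq\rho(\tilde\alpha,\tilde b,\tilde c)$, and use it to identify the two filtered $\varphi$-modules. In the basis of $D$ given by the first triple, the two \'etale frames are $Y$ and $gY$, where $g-1$ has coefficients in $\varpi\oE$. By \S\ref{ssec:forward}, $Y$ satisfies the hypothesis of Proposition~\ref{prop:newton}. The frame $Y_0$ of the first triple gives the solution of (a) and (b), with $\Delta=0$.

Translate the second triple by $(g^0)^{-1}$. By Lemma~\ref{lem:compare}(1), its normalized solution at $0$ is then
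$$\tilde Av^{\tilde\alpha}=(1+X)\,Y\kappa$$
with $\kappa$ constant and $w_J(X)\geq N/5$. Hence $v^\alpha\kappa v^{-\tilde\alpha}=1+\Delta$ with $w_{p/4}(\Delta)\geq N/5$. The diagonal entries show that $\tilde\alpha=\alpha$, so $\Delta$ is $\alpha$-resonant. After translating again by $(1+X^0)^{-1}$, we have $X^0=0$. Then $(X,\Delta)$ solves (a) and (b). By uniqueness, the two triples and their frames coincide. So the isomorphism is induced by some $\tau$. This $\tau$ is unique, since it is determined by $g$.
\end{proof}

\subsection{From points to rings}\label{ssec:rings}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $R=R(\lambda,\ttt,\rhobar)$.

\emph{The homomorphism.}
Let $S'$ be the power series ring over $\widetilde S_\alpha$ in $nf$ variables parametrizing the lifts $c$ of $\bar c$. It is normal and flat over $\oE$. So an element of $S'[1/p]$ lies in $S'$ as soon as all its values at $\overline\Q_p$-points are integral \cite[Proposition~7.3.6]{dJ}. By Lemma~\ref{lem:solutions}(2), $A$ and $A'$ have coefficients in $S'[1/p]$, and the bounds of Lemma~\ref{lem:bounds} hold for the supremum norm.

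We can therefore run the contraction of Proposition~\ref{prop:forward} over $S'[1/p]$. It gives a matrix $\Phi\equiv A'c\pmod p$ such that $\Phi^{\pm1}$ has coefficients in $S'$ tending to $0$. This is an \'etale $\varphi$-module over $S'$. It defines a representation of $G_\infty$ on a free $S'$-module, which specializes to $\rho(\alpha,b,c)$ at each point.

Let $S''_\alpha$ be the power series ring over $S'$ in $n^2$ variables parametrizing the bases of this module which lift the standard basis of $\rhobar$. Since $S''_\alpha$ is reduced and flat, the next two assertions can be checked at its points. First, the representation factors through the group $\Gamma$ of Lemma~\ref{lem:image}, so it extends to $G_F$. Second, it defines a homomorphism $R\to S''_\alpha$.

Choose a lift $\varepsilon^R$ of $\bar\varepsilon$ to the universal \'etale $\varphi$-module over $R$. Over $S''_\alpha$ we have $\varepsilon^R=\varepsilon g$ with $g$ homogeneous and residually equal to $1$. We send the variables $T$ to the entries of $g^0-1$.

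\emph{Finiteness.}
Let $\Lambda$ be an Artinian quotient of $S''_\alpha$ killed by the maximal ideal of $R[[T]]$. Over $\Lambda$, we have $g^0=1$ and $\Phi\varphi(g)=g\Phibar$. The exponents of $\Phi^{\pm1}$ and $\Phibar{}^{\pm1}$ lie in $(-2C-2,0]$. Suppose that $g$ has lowest exponent $-\gamma<0$. Then $\varphi(g)=\Phi^{-1}g\Phibar$ gives $(p-1)\gamma<4C+4$, which contradicts $\gamma\geq N/p$. The relation $g^+=(\Phi\varphi(g^+)\Phibar{}^{-1})^+$ gives $g^+=0$ in the same way. So $g=1$ and $A'c=\Phi=\Phibar$. Hence $c=\bar c$, and $b=\bar b$ by \eqref{eq:fuchs}.

Over $S'/(\varpi,b-\bar b,c-\bar c)$, the proof of Lemma~\ref{lem:bounds} shows that $\Phi=\Phibar$, so the representation is constant there. As $g=1$, the basis over $\Lambda$ is the standard one. Thus $\Lambda$ is a quotient of $\widetilde S_\alpha/(\varpi,b-\bar b)$. This ring is finite, and it is $k_E$ if $S_\alpha$ is normal and nonzero. By Nakayama's lemma, $R[[T]]\to S''_\alpha$ is finite, and it is surjective when $S_\alpha$ is normal.

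\emph{The generic fibre.}
Consider the finite morphism
$$\coprod_\alpha\Spec S''_\alpha[1/p]\longrightarrow\Spec R[[T]][1/p].$$
Its source is normal, and so is its target by \cite[Theorem~3.3.8]{Ki2}. Translating a triple by $\tau$ multiplies $g^0$ by $\tau$. By Theorem~\ref{thm:points}, the $\overline\Q_p$-points of the target are therefore in bijection with the Fuchsian triples equipped with a basis of $\rho(\alpha,b,c)$ lifting the standard one.

So the morphism is surjective. Moreover, a point lying over the normal locus of $S_\alpha[1/p]$ is alone in its fibre, and such points are dense. It follows that each component of the target has exactly one component of the source above it, and that the degree is $1$. A finite birational morphism to a normal scheme is an isomorphism. The normal ring $\prod_\alpha S''_\alpha$ is thus the normalization of $R[[T]]$.
\end{proof}

\end{document}
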